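\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\Int}{int}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Finitely presented maximal subgroups of $\SL(n,\Z)$]{Finitely presented maximal subgroups of infinite index in $\SL(n,\Z)$}
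\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bend hyperbolic lattices inside $\GL(n,\Z)$ and obtain thin subgroups that cannot be enlarged: outside a fixed finite extension, any additional matrix generates all of $\GL(n,\Z)$ with them. It follows that for every $n\geq4$ the group $\SL(n,\Z)$, and each of its finite index subgroups, has infinitely many conjugacy classes of finitely presented maximal subgroups of infinite index. For $n\geq4$ this answers the question, going back to Margulis and Soifer, of whether a maximal subgroup of infinite index of $\SL(n,\Z)$ can be finitely generated.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\Gamma$ be an arithmetic lattice in a simple Lie group. A subgroup of $\Gamma$ is \emph{thin} if it is Zariski-dense and has infinite index \cite{Sarnak}. Many thin groups that are not free come from the bending construction of Johnson and Millson \cite{JohnsonMillson}. Audibert \cite{Audibert} bends Fuchsian representations to find thin Hitchin surface groups in uniform lattices of split groups. Ballas and Long \cite{BallasLong} bend arithmetic hyperbolic manifolds to find thin subgroups in lattices of $\SL(n,\R)$. Further thin groups, or surface groups in lattices, appear in \cite{LongReidThistlethwaite}, \cite{ADLM} and, very recently, in \cite{Lee} and \cite{LuoYu}.

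These results describe which groups occur as thin subgroups. This paper is about how much room is left between a thin subgroup and the lattice. We show that there can be none: a finitely generated thin subgroup of $\SL(n,\Z)$ can be a maximal subgroup.

Answering a question of Platonov, Margulis and Soifer \cite{MargulisSoifer} proved that a finitely generated linear group has a maximal subgroup of infinite index unless it is virtually solvable. They construct a subgroup that surjects onto every finite quotient and enlarge it with Zorn's lemma. Finitely generated free subgroups with this surjectivity property were found by Soifer and Venkataramana \cite{SoiferVenkataramana}. For $\SL(n,\Z)$, Gelander and Meiri \cite{GelanderMeiri} produced $2^{\aleph_0}$ maximal subgroups of infinite index, with various dynamical properties, using infinite ping-pong systems. These methods give no control on the number of generators of the maximal subgroup. Whether it can be finitely generated is a question that goes back to Margulis and Soifer, see \cite{GelanderMeiri} and the survey \cite{GGS}. To our knowledge no example was known for any $n\geq3$.

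Our examples are explicit. Let $n\geq4$. For an integer $c\geq2$ consider the quadratic form
$$q_c=-y_0^2+y_1^2+\dots+y_{n-2}^2+c\,\psi^2$$
in the coordinates $y_0,\dots,y_{n-2},\psi$ of $\R^n$. Its group of integral isometries acts on a hyperbolic space, and the translates of the hyperplane $\psi=0$ cut that space into chambers. Call a positive odd integer $k$ \emph{admissible} if $8k^2+1$ is a square. There are infinitely many such integers, given by the odd powers of $3+\sqrt8$. Put
$$a=8k^2,\qquad b=8k^2+1.$$
Take the chamber of $q_a$ on one side of $\psi=0$ and the chamber of $q_b$ on the other side. We let $\Lambda_k<\GL(n,\Z)$ be the group generated by their two stabilizers. The first case is $(a,b)=(8,9)$. As an abstract group, $\Lambda_k$ is a hyperbolic lattice of the kind introduced by Gromov and Piatetski-Shapiro \cite{GPS}. Its embedding in $\GL(n,\Z)$ is a bending of that lattice.

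\begin{theorem}
\label{theodichotomy}
Let $n\geq4$ and let $k$ be admissible. The group $\Lambda_k$ is finitely presented, and there is a subgroup $M_k$ of $\GL(n,\Z)$ containing it such that:
\begin{enumerate}
\item $\Lambda_k$ has finite index in $M_k$, and $M_k$ has infinite index in $\GL(n,\Z)$;
\item $\Lambda_k$ surjects onto every finite quotient of $\GL(n,\Z)$;
\item a subgroup of $\GL(n,\Z)$ that contains a finite index subgroup of $\Lambda_k$ either lies in $M_k$ or has finite index in $\GL(n,\Z)$.
\end{enumerate}
\end{theorem}

The group $M_k$ is the stabilizer, up to sign, of the rational points of a cone $\Omega$ tiled by the translates of the two chambers. The proof of (3) rests on one observation. If a matrix $h$ moves $\Omega$, then the tangent hyperplane at some cusp of $\Omega$ cuts through $h\Omega$ or $h^{-1}\Omega$, say the former. This hyperplane is rational and the chambers are arithmetic, so it has an infinite stabilizer in $h\Lambda_kh^{-1}$. Together with the cusp group, this stabilizer generates two commuting transvections, and a theorem of Venkataramana \cite{Venkataramana} then forces finite index. The idea of proving maximality through Venkataramana's theorem is due to Gelander and Meiri \cite{GelanderMeiri}. They add new generators for each matrix $h$, while here a single finitely presented group deals with every $h$.

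\begin{theorem}
\label{theomaximal}
Let $n\geq4$ and let $\Gamma$ be a finite index subgroup of $\GL(n,\Z)$, for instance $\SL(n,\Z)$. For every admissible $k$, the group $M_k\cap\Gamma$ is a finitely presented maximal subgroup of infinite index of $\Gamma$. These subgroups fall into infinitely many conjugacy classes.
\end{theorem}

The map $\Aut(F_n)\to\GL(n,\Z)$ is onto and its kernel is finitely generated \cite{Magnus}. Taking preimages of $M_k$ gives the following.

\begin{corollary}
For $n\geq4$, the groups $\Aut(F_n)$ and $\Out(F_n)$ have finitely generated maximal subgroups of infinite index.
\end{corollary}

We do not settle the case $n=3$, where bending produces surface groups, nor the case of uniform lattices. Our argument needs cusps of rank at least two.\\

\noindent
\textbf{Organisation of the paper.} Section 1 collects facts on Lorentzian forms and on finite index subgroups of $\SL(n,\Z)$. Section 2 constructs $\Lambda_k$ and $M_k$ and proves part (1) of Theorem \ref{theodichotomy}. Part (2) is proved in Section 3. Section 4 contains the proofs of part (3) and of Theorem \ref{theomaximal}.\\

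\noindent
\textbf{Notation.} We write $V=\R^n$ and $L=\Z^n$. The standard basis is $e_0,\dots,e_{n-2},e$ and the dual basis is $y_0,\dots,y_{n-2},\psi$. For a vector $z$ and a linear form $\phi$, the map $y\mapsto\phi(y)z$ is denoted by $z\otimes\phi$. Matrices act on linear forms by $g\phi=\phi\circ g^{-1}$. The matrix units are denoted by $E_{ij}$. From Section 2 on, $n\geq4$.

\tableofcontents

\section{Background}

\subsection{Lorentzian forms}

Let $q$ be a quadratic form, with bilinear form normalized by $\la y,y\ra=q(y)$. A non-zero vector $v$ is \emph{null} if $q(v)=0$. We call $q$ \emph{Lorentzian} if it has signature $(m,1)$ with $m\geq1$. In that case $\{q<0\}$ consists of two opposite convex cones. The rays of one of them form the hyperbolic space $\mathbb{H}^m$, and the null rays in its closure form the sphere at infinity. The reverse Cauchy--Schwarz inequality reads
\begin{equation}
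\label{eqCS}
\la y,z\ra^2\geq q(y)q(z)\qquad\text{whenever }q(y)<0.
\end{equation}

\begin{theorem}[Borel--Harish-Chandra \cite{BHC}, see also \cite{Morris}]
\label{theoBHC}
Let $S$ be a rational subspace of $V$ and let $q$ be a rational form of signature $(m,1)$ on $S$. Assume that $m\geq2$, or that $m=1$ and $q$ has no rational null vector. Then the isometries of $S$ that preserve $S\cap L$ form a finitely presented lattice $\Theta$ in $\OO(m,1)$. For every $t\neq0$, the group $\Theta$ has finitely many orbits on $\{y\in S\cap L\mid q(y)=t\}$.
\end{theorem}

We use two standard consequences. First, no finite index subgroup of $\Theta$ preserves a rational line of $S$. For $m\geq2$ this follows from Borel's density theorem, and for $m=1$ the only invariant lines are the null ones. Second, if $m\geq2$, every $\Theta$-orbit in $\mathbb{H}^m$ or in the sphere at infinity accumulates at every point of that sphere.

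\subsection{Eichler transformations}

Let $q$ be a quadratic form over a field of characteristic different from $2$. For a null vector $v$ and $u\in v^\perp$ put
$$N_{v,u}=u\otimes\la v,\cdot\ra-v\otimes\la u,\cdot\ra .$$
Then $N_{v,u}^2=-q(u)\,v\otimes\la v,\cdot\ra$ and $N_{v,u}^3=0$. The \emph{Eichler transformation}
$$\mathcal{E}_{v,u}=\exp N_{v,u}=1+N_{v,u}+\tfrac12N_{v,u}^2$$
is an isometry that fixes $v$, and $u\mapsto\mathcal{E}_{v,u}$ is a homomorphism. We denote its image by $U_v$. If the bilinear form is integral on $L$, then $\mathcal{E}_{v,u}\in\SL(n,\Z)$ for $v\in L$ and $u\in2L$.

\begin{lemma}
\label{lemmaopposite}
Assume that $q$ is non-degenerate, of dimension at least $3$, and that $v,v'$ are null vectors with $\la v,v'\ra\neq0$. Then the group generated by $U_v$ and $U_{v'}$ contains $U_z$ for every null vector $z$.
\end{lemma}

\begin{proof}
Normalize $\la v,v'\ra=1$. The null vectors $v''$ with $\la v,v''\ra=1$ are the vectors $\mathcal{E}_{v,u}v'=v'+u-\frac12q(u)v$, where $u\perp v,v'$. So the group contains $U_{v''}$ for all of them. These vectors span the space, hence one of them satisfies $\la v'',z\ra\neq0$. By the same formula, an element of $U_{v''}$ maps the line of $v$ to the line of $z$.
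\end{proof}

\subsection{Subgroups of finite index}

\begin{theorem}
\label{theoCSP}
Let $n\geq3$.
\begin{enumerate}
\item Every finite index subgroup of $\SL(n,\Z)$ contains the kernel of the reduction modulo some positive integer \cite{BLS}, \cite{Mennicke}.
\item For every $m\geq1$, the matrices $1+mE_{ij}$ with $i\neq j$ generate a finite index subgroup of $\SL(n,\Z)$ \cite{Tits}.
\end{enumerate}
\end{theorem}

Let $\Delta<\SL(n,\Z)$ and let $\phi\neq0$ be a rational linear form. We denote by $T(\phi)$ the set of rational vectors $z\in\ker\phi$ such that $1+m\,z\otimes\phi\in\Delta$ for some integer $m\geq1$. It is a vector space over $\Q$, and $T(\gamma\phi)=\gamma T(\phi)$ for $\gamma\in\Delta$. The next statement is a special case of a theorem of Venkataramana \cite{Venkataramana}. We include its short proof.

\begin{proposition}
\label{propVenky}
Let $n\geq3$ and let $\Delta<\SL(n,\Z)$ be Zariski-dense. If $\dim T(\phi)\geq2$ for some $\phi$, then $\Delta$ has finite index.
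\end{proposition}

\begin{proof}
Pick independent vectors $z_1,z_2\in T(\phi)$ and suppose that $T(\phi)$ does not span $\ker\phi$. For $g\in\SL(n,\R)$ the vector
$$z(g)=\phi(gz_1)\,gz_2-\phi(gz_2)\,gz_1$$
lies in $\ker\phi$. The conditions that $z(g)$ is outside the span of $T(\phi)$, and that $(g\phi)(z_1)\neq0$, define non-empty Zariski-open sets. So some $\gamma\in\Delta$ satisfies both. Put $\alpha=\gamma\phi$ and $z=z(\gamma)\in T(\alpha)$. Since $\phi(z)=0$, the commutator of $1+m\,z\otimes\alpha$ and $1+m\,z_1\otimes\phi$ is $1+m^2\alpha(z_1)\,z\otimes\phi$. Hence $z\in T(\phi)$, which is absurd.

Thus $T(\alpha)$ spans $\ker\alpha$ for every $\alpha\in\Delta\phi$. This orbit contains a basis of $V^*$. In the dual basis, $\Delta$ contains all the matrices $1+mE_{ij}$, $i\neq j$, for some $m\geq1$. A rational change of basis replaces $\SL(n,\Z)$ by a commensurable group, so Theorem \ref{theoCSP} applies.
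\end{proof}

\section{Construction of the thin subgroups}

We fix an admissible $k$, write $a=8k^2$ and $b=a+1=l^2$ with $l>0$, and drop $k$ from the notation. The letter $c$ stands for $a$ or $b$.

\subsection{Walls and chambers}

Let $W=\ker\psi$. The forms $q_a$ and $q_b$ have the same restriction $q_0$ to $W$, and $q_0$ is unimodular on $W\cap L$. We write $\la\cdot,\cdot\ra_c$ for the bilinear form of $q_c$, and omit the index if one argument lies in $W$. Put
$$K_c=\{q_c<0,\ y_0>0\},\qquad \Pi=K_a\cap W=K_b\cap W.$$
Let $O_c$ be the group of elements of $\GL(n,\Z)$ that preserve $q_c$ and $K_c$. The stabilizer $C$ of $e$ in $O_c$ is the group of integral isometries of $q_0$ that preserve $\Pi$, extended by the identity on $e$. It is the same for $c=a$ and $c=b$. The group $O_c$ also contains the reflection $\sigma=\Diag(1,\dots,1,-1)$.

\begin{definition}
A \emph{wall} of $K_c$ is a set $g\Pi$ with $g\in O_c$. Its \emph{poles} are the vectors $\pm ge$. To a pole $f=ge$ we attach the integral linear form $\psi_f=g\psi=\frac1c\la f,\cdot\ra_c$. It vanishes on the wall, and $\psi_f(f)=1$.
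\end{definition}

\begin{lemma}
\label{lemmapoles}
Let $f=w+se$, with $w\in W$, be a pole different from $\pm e$. Then $w$ is a non-zero element of $cL$, $|s|\geq1$ and $q_0(w)\leq0$. Distinct walls of $K_c$ are disjoint.
\end{lemma}

\begin{proof}
The restriction of $\psi_f$ to $W$ is $\frac1c\la w,\cdot\ra$. It is integral and $q_0$ is unimodular, so $w\in cL$. The equation $q_0(w)+cs^2=c$ then gives $s^2\equiv1\pmod c$. Hence $s\neq0$ and $q_0(w)\leq0$. Moreover $w\neq0$ because $f\neq\pm e$. Therefore $\la w,\cdot\ra$ does not vanish at any point of $\Pi$.
\end{proof}

The poles are integral vectors of fixed norm, so the walls form a locally finite family in $K_c$. A \emph{chamber} is the closure in $K_c$ of a component of their complement. By Lemma \ref{lemmapoles}, a wall that meets a chamber $P$ is contained in it, and is then called a wall of $P$. Its \emph{outward pole} is the pole $f$ with $\psi_f\leq0$ on $P$. These inequalities define $P$ inside $K_c$, and the sets $K_c\cap\{\psi_f>0\}$ are pairwise disjoint.

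The reflections in the walls generate the normal closure $R_c$ of $\sigma$ in $O_c$. As for any discrete reflection group, $R_c$ acts simply transitively on the chambers, and every $R_c$-orbit meets a given chamber exactly once.

Let $P_a$ be the chamber of $K_a$ that contains $\Pi$ and lies in $\{\psi\geq0\}$. Let $P_b$ be the chamber of $K_b$ that contains $\Pi$ and lies in $\{\psi\leq0\}$. Denote by $A_c$ the stabilizer of $P_c$ in $O_c$. Then
$$O_c=R_c\rtimes A_c.$$
In particular $A_c$ is finitely presented. Since $O_c$ is transitive on poles, $A_c$ is transitive on the walls of $P_c$. The stabilizer of $\Pi$ in $A_c$ is $C$.

Let $Z_c$ be the closed convex cone of all $y\in V$ such that $\psi_f(y)\leq0$ for every outward pole $f$ of $P_c$. Let $\partial P_c$ be the set of null rays in $Z_c\cap\overline{K_c}$.

\begin{lemma}
\label{lemmaboundary}
The cone $Z_c$ is the closure of $P_c$ in $V$. The set $\partial P_c$ is connected, and the boundaries at infinity of the walls of $P_c$ are dense in it.
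\end{lemma}

\begin{proof}
The set $\partial P_c$ is the complement, in the sphere at infinity, of the pairwise disjoint open round balls $\{\psi_f>0\}$. It has empty interior. Indeed, every non-empty open subset of the sphere meets the boundary of some wall of $K_c$, so it has points on both sides of that wall, whereas $P_c$ lies on one side.

It follows that a connected neighbourhood of a point of $\partial P_c$ meets one of the balls, and hence its boundary. This is the density statement. The sphere has dimension $n-2\geq2$, so the boundary of each ball is connected. The complement of finitely many of the balls is therefore connected, and so is the decreasing intersection $\partial P_c$ of these compact sets.

Suppose that $Z_c\not\subset\overline{K_c}$. Then $Z_c$ has an interior point outside $\overline{K_c}$. A generic segment from that point to the interior of $P_c$ crosses the boundary of $K_c$ at a non-zero interior point of $Z_c$. This gives an interior point of $\partial P_c$, which is impossible. So $Z_c\subset\overline{K_c}$, and $Z_c=\overline{P_c}$ by convexity.
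\end{proof}

We also need cusps that lie on no wall.

\begin{lemma}
\label{lemmacusp}
There is a primitive null vector $v_c\in L\cap\overline{P_c}$, not in $W$, such that
\begin{itemize}
\item the form $\la v_c,\cdot\ra_c$ vanishes modulo every prime that divides $c$, and
\item $\mathcal{E}_{v_c,u}\in A_c$ for every $u\in2L\cap v_c^\perp$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $v=2k(2e_0+e_1+e_2)+e$ if $c=a$, and $v=le_0+e$ if $c=b$. This is a primitive null vector, and $\la v,\cdot\ra_c$ is divisible by $2k$, respectively by $l$. On the other hand $\la w,L\ra=\Z$ for every primitive $w\in W\cap L$. So no $O_c$-translate of $v$ lies in $W$. That is, $\psi_f(v)$ is a non-zero integer for every pole $f$.

The vector $v'=v-\psi_f(v)f$ satisfies $q_c(v')=-c\,\psi_f(v)^2\leq-1$. If $y$ lies in the wall with pole $f$, then \eqref{eqCS} gives $\la y,v\ra_c^2=\la y,v'\ra_c^2\geq|q_c(y)|$. Hence the horoball $\{y\in K_c\mid\la y,v\ra_c^2<|q_c(y)|\}$ meets no wall. It lies in a single chamber, which is then preserved by the stabilizer of $v$ in $O_c$. We take for $v_c$ the image of $v$ under an element of $O_c$ that maps this chamber to $P_c$.
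\end{proof}

\subsection{Bending}

\begin{definition}
Let $\Lambda<\GL(n,\Z)$ be the group generated by $A_a$ and $A_b$. Put
$$\Omega=\Lambda P_a\cup\Lambda P_b,\qquad\Omega_\Q=\Omega\cap\Q^n,\qquad M=\{g\in\GL(n,\Z)\mid g\Omega_\Q=\pm\Omega_\Q\}.$$
The \emph{walls of $\Omega$} are the sets $\gamma\Pi$ with $\gamma\in\Lambda$.
\end{definition}

The set $\Omega_0=\Int P_a\cup\Pi\cup\Int P_b$ is open and connected. It meets its image under every element of $A_a\cup A_b$, and $\Omega=\Lambda\Omega_0$. Hence $\Omega$ is an open connected cone.

Convexity after bending is known in great generality, see \cite{BallasMarquis}. We prove what we need directly, by a ping-pong argument with the convex cones
$$D^+=\Pi+\R_{>0}\,e,\qquad D^-=\Pi-\R_{>0}\,e.$$
They do not depend on $c$. We have $P_a\subset\Pi\cup D^+$ and $P_b\subset\Pi\cup D^-$.

\begin{lemma}
\label{lemmacaps}
Let $g\in A_a\setminus C$ and let $f=-ge$ be the outward pole of $g\Pi$. Then
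$$g(\Pi\cup D^-)=g\Pi+\R_{\geq0}f\subset D^+.$$
On this set $\psi>\psi_f$ and $2k|\psi|\leq y_0$. The same holds for $g\in A_b\setminus C$, with the signs of $e$ and $\psi$ reversed and with $D^+$ and $D^-$ exchanged.
\end{lemma}

\begin{proof}
Write $f=w+se$ as in Lemma \ref{lemmapoles}. The form $\psi_f$ is negative on $\Pi$, so $\la w,\cdot\ra$ is negative on $\Pi$. Hence $w\in\overline\Pi$ and $y_0(w)>0$. Exchange the roles of the two walls. The outward pole of $\Pi$ is $-e$, and $\psi_f(-e)=-s$. So the component $-e+sf$ of $-e$ along the span of $g\Pi$ also has positive $y_0$-coordinate. This coordinate is $s\,y_0(w)$, whence $s\geq1$.

Thus $f\in\overline{D^+}$. Moreover $g\Pi\subset K_a\cap\{\psi>0\}\subset D^+$. This gives the inclusion. For $y=y'+tf$ with $y'\in g\Pi$ and $t\geq0$ we get $\psi(y)=\psi(y')+ts>t=\psi_f(y)$.

Finally, $c\,\psi^2<y_0^2$ on $K_c$. Since $y_0(w)\geq c$, we also have $cs^2=c-q_0(w)\leq2y_0(w)^2$. As $c\geq8k^2$, the inequality $2k|\psi|\leq y_0$ holds on $K_c$ and at $f$, hence on $g\Pi+\R_{\geq0}f$. The argument for $A_b$ is the same.
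\end{proof}

\begin{proposition}
\label{propamalgam}
We have $\Lambda=A_a*_CA_b$, so $\Lambda$ is finitely presented. Moreover
\begin{equation}
\label{eqbound}
\Omega\subset\{y\in\Pi+\R e\mid 2k|\psi(y)|\leq y_0(y)\}.
\end{equation}
In particular $y_0$ is positive on $\overline\Omega\setminus\{0\}$.
\end{proposition}

\begin{proof}
Let $g_1\cdots g_j$ be a non-empty word whose letters lie alternately in $A_a\setminus C$ and $A_b\setminus C$. By Lemma \ref{lemmacaps} it maps $\Pi$ into $D^+\cup D^-$, so it does not belong to $C$. This proves the first statement, since $C$ is finitely generated.

The sets $P_a$ and $P_b$ satisfy \eqref{eqbound}. Any other translate has the form $g_1\cdots g_jP_c$, with a word as above and $g_j\notin A_c$. By Lemma \ref{lemmacaps} it lies in $g_1(\Pi\cup D^-)$ if $g_1\in A_a$, and in $g_1(\Pi\cup D^+)$ if $g_1\in A_b$. These sets satisfy \eqref{eqbound} as well.
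\end{proof}

\begin{remark}
The matrix $\Diag(1,\dots,1,\sqrt c)$ commutes with $C$ and conjugates $A_c$ into the standard group $\OO(n-1,1)$. The two conjugates generate the lattice obtained by gluing the finite volume hyperbolic orbifolds defined by $P_a$ and $P_b$ along their common boundary, as in \cite{GPS} and \cite{Vinberg}. The group $\Lambda$ is conjugate to the bending of this lattice along $C$ with parameter $\sqrt{a/b}$. We will not use this description.
\end{remark}

\subsection{The invariant cone}

Put $v_*=v_a$, and let $\phi_*$ be the primitive integral linear form that is a positive multiple of $-\la v_*,\cdot\ra_a$. The hyperplanes $\ker\gamma\phi_*$, for $\gamma\in\Lambda$, determine the rational points of $\Omega$ in the following sense.

\begin{proposition}
\label{propcone}
Let $\mathcal{O}\subset V$ be a connected open set that meets none of the hyperplanes $\ker\gamma\phi_*$, $\gamma\in\Lambda$. Then $\mathcal{O}\cap\Q^n$ is contained in $\Omega$ or in $-\Omega$.
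\end{proposition}

\begin{proof}
Let $\Phi$ be the closure of the orbit $\Lambda\phi_*$ in the sphere of rays of $V^*$. Let $\Phi_c$ be the set of rays of the forms $-\la v,\cdot\ra_c$ with $v\in\partial P_c$.

We first show that $\Phi$ is connected and contains $\Phi_a$ and $\Phi_b$. Since $v_*\notin W$, its $W$-component lies in $\Pi$. So the $C$-orbit of the ray of $v_*$ accumulates at every null ray $v$ of $\overline\Pi$, and $\Phi$ contains the corresponding forms $-\la v,\cdot\ra$. These forms belong to both $\Phi_a$ and $\Phi_b$. By Lemma \ref{lemmaboundary}, their $A_c$-translates are dense in $\Phi_c$, and $\Phi_c$ is connected. Hence $\Phi_a\cup\Phi_b$ is a connected subset of $\Phi$. It contains $\phi_*$ and meets its image under every element of $A_a\cup A_b$. So its $\Lambda$-translates form a connected dense subset of $\Phi$.

No $\phi\in\Phi$ vanishes at a point of $\mathcal{O}$. Otherwise $\phi$ would take both signs on $\mathcal{O}$, and so would some $\gamma\phi_*$. By connectedness, $\phi(y)$ has constant sign on $\Phi\times\mathcal{O}$. Replacing $\mathcal{O}$ by $-\mathcal{O}$ if necessary, we assume that the sign is positive.

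It remains to prove that an integral vector $y$ on which all of $\Phi$ is positive lies in $\Omega$. This condition is $\Lambda$-invariant. It implies that $-\la v,y\ra>0$ for every null $v\in\overline\Pi$, which means that $y\in\Pi+\R e$. Hence $y\in\gamma(\Pi+\R e)$ for every $\gamma\in\Lambda$.

Replace $y$ by a $\Lambda$-translate for which the integer $|\psi(y)|$ is minimal. Suppose that $\psi(y)\geq0$, the other case being symmetric. Let $g\in A_a\setminus C$ and $f=-ge$. If $\psi_f(y)>0$, then $y\in g\Pi+\R_{>0}f$, and Lemma \ref{lemmacaps} gives
$$|\psi(g^{-1}y)|=\psi_f(y)<\psi(y).$$
This contradicts minimality. Thus $y\in Z_a=\overline{P_a}$. If $y$ were null, then $-\la y,\cdot\ra_a\in\Phi_a$ would vanish on $y$. So $y\in P_a$.
\end{proof}

\subsection{Proof of Theorem \ref{theodichotomy} (1)}

Let $X$ be the set of pairs $(y,\xi)$ where $y\in\Omega\cap L$, where $\xi$ is an integral linear form that is positive on $\overline\Omega\setminus\{0\}$, and where $\xi(y)=1$. By Proposition \ref{propamalgam} it contains $(e_0,y_0)$.

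\begin{lemma}
\label{lemmaorbits}
The group $\Lambda$ has finitely many orbits on $X$.
\end{lemma}

\begin{proof}
It is enough to consider pairs $(y,\xi)\in X$ with $y\in P_c$. We claim that $|q_c(y)|\leq c$.

Suppose first that $\xi(f)\leq0$ for some outward pole $f$ of $P_c$. Applying an element of $A_c$, we may assume that $f$ is the outward pole of $\Pi$. Then $y=w-tf$ with $w\in\Pi$ and $t\geq0$, so $\xi(w)\leq1$. The restriction of $\xi$ to $W$ is integral and positive on $\overline\Pi\setminus\{0\}$. It therefore equals $-\la z,\cdot\ra$ for some $z\in\Pi\cap L$. By \eqref{eqCS},
$$1\geq\xi(w)^2\geq|q_0(w)|\geq|q_c(y)|.$$

Suppose now that $\xi(f)>0$ for all outward poles $f$. Write $\xi=-\la z,\cdot\ra_c$. Then $\psi_f(z)<0$ for all these poles, so $z\in Z_c\subset\overline\Omega$. Hence $-q_c(z)=\xi(z)$ is positive. It belongs to $\frac1c\Z$ because $\xi$ is integral. By \eqref{eqCS} we get $1=\xi(y)^2\geq|q_c(y)|/c$. The claim is proved.

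By Theorem \ref{theoBHC}, the possible vectors $y$ lie in finitely many $O_c$-orbits. Since $O_c=R_c\rtimes A_c$, each of these meets $P_c$ in a single $A_c$-orbit. For a given $y$ there are finitely many $\xi$, because $y$ is an interior point of $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theodichotomy} (1)]
Let $M_0$ be the stabilizer of $\Omega_\Q$. It contains $\Lambda$, has index two in $M$, and acts on $X$. The stabilizer of $(y,\xi)$ in $M_0$ permutes the finite set $\{z\in\Omega\cap L\mid\xi(z)\leq t\}$, which spans $V$ for large $t$. So this stabilizer is finite, and Lemma \ref{lemmaorbits} shows that $[M_0:\Lambda]<\infty$.

Let $y\in\Omega_\Q$ with $\psi(y)>0$. For large $m$ the matrix $1-m\,e_0\otimes\psi$ maps $y$ to a vector with negative $y_0$-coordinate. So no positive power of $1-e_0\otimes\psi$ lies in $M_0$, and $M$ has infinite index in $\GL(n,\Z)$.
\end{proof}

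\section{Strong approximation}

We now show that $\Lambda^1=\Lambda\cap\SL(n,\Z)$ surjects onto every congruence quotient of $\SL(n,\Z)$. For a prime $p$, let $G_p$ be the image of $\Lambda$ in $\GL(n,\F_p)$. If $G_p$ contains $\SL(n,\F_p)$, then $\Lambda^1$ surjects onto $\SL(n,\F_p)$, because this group is perfect.

\subsection{Odd primes}

\begin{lemma}
\label{lemmaodd}
For every odd prime $p$, the group $G_p$ contains $\SL(n,\F_p)$.
\end{lemma}

\begin{proof}
All vectors and forms in this proof are taken modulo $p$. The group $C$ contains the sign changes and the permutations of $e_1,\dots,e_{n-2}$, and the reflection in $e_0+e_1+e_2$. The sign changes force a $C$-invariant subspace of $W$ to be spanned by basis vectors. The other elements then show that $C$ is irreducible on $W$, and hence on $W^*$.

Let $u\in W$ be null. Put $B=e\otimes\la u,\cdot\ra$ and $B'=u\otimes\psi$. For the form $q_c$ we have $N_{u,e}=B-cB'$. We claim that $\exp(B-cB')\in G_p$ for both values of $c$.

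Suppose that $p\nmid c$, so that $q_c$ is non-degenerate. By Lemma \ref{lemmacusp}, $G_p$ contains $U_v$ for $v=v_c$. Write $v=w+te$ with $w\in W$. Then $w\neq0$, as $e$ is not null. By irreducibility the vectors $gw-w$, for $g\in C$, span $W$. So one of them is not orthogonal to $w$, and for this $g$ we get
$$\la v,gv\ra_c=\la v,gv-v\ra_c=\la w,gw-w\ra\neq0.$$
By Lemma \ref{lemmaopposite}, $G_p$ contains all the Eichler transformations of $q_c$. The claim follows.

Suppose that $p\mid c$. By Lemma \ref{lemmacusp}, $v_c$ spans the radical $\F_pe$ of $q_c$. The reduction of the lattice $L\cap v_c^\perp$ has dimension $n-1$, so it contains a vector $u'$ outside the radical. Then $\mathcal{E}_{v_c,2u'}$ reduces to $1+e\otimes\lambda$ with $\lambda\neq0$ and $\lambda(e)=0$. Conjugating by $C$ and taking products, we obtain $1+e\otimes\lambda$ for every $\lambda$ with $\lambda(e)=0$. In particular $1+B=\exp(B-cB')$ lies in $G_p$.

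We have $B^2=B'^2=BB'=0$. So the matrices $1+\alpha B+\beta B'+\gamma B'B$ form a Heisenberg group of order $p^3$. Since $b-a=1$, it is generated by $\exp(B-aB')$ and $\exp(B-bB')$. Hence $1+B$ and $1+B'$ lie in $G_p$. The null vectors $e_0\pm e_i$ span $W$. Therefore $G_p$ contains all the elementary matrices of the last row and of the last column, and these generate $\SL(n,\F_p)$.
\end{proof}

\subsection{The prime 2}

\begin{lemma}
\label{lemmatwo}
We have $G_2=\SL(n,\F_2)$.
\end{lemma}

\begin{proof}
Since $\sigma\equiv1\pmod2$, the groups $A_c$ and $O_c$ have the same image modulo $2$. Each vector $r$ in Table \ref{Table1} defines a reflection $y\mapsto y-2\la y,r\ra_c\,r/q_c(r)$ that lies in $O_c$. The last column gives its reduction, which therefore belongs to $G_2$.

\begin{table}[htbp]
\centering\small
\begin{tabular}{|c|c|c|l|}
\hline
$r$ & $c$ & $q_c(r)$ & reflection modulo $2$\\
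\hline\hline
$(2k^2,\,2k^2-2,\,0;\,1)$ & $a$ & $4$ & $s_1=1+e\otimes y_0$\\
\hline
$(4k^2,\,4k^2-1,\,1;\,1)$ & $a$ & $2$ & $s_2=1+(e_1+e_2+e)\otimes(y_1+y_2)$\\
\hline
$(4k^2,\,4k^2-1,\,0;\,1)$ & $b$ & $2$ & $s_3=1+(e_1+e)\otimes(y_1+\psi)$\\
\hline
$(2k^2+1,\,2k^2-1,\,1;\,1)$ & $b$ & $2$ & $s_4=1+(e_0+e_1+e_2+e)\otimes(y_0+y_1+y_2+\psi)$\\
\hline
\end{tabular}
\medskip
\caption{The symbol $(r_0,r_1,r_2;1)$ stands for $r_0e_0+r_1e_1+r_2e_2+e$. The first line uses that $k$ is odd.}
\label{Table1}
\end{table}

The element $s_3$ exchanges $e_1$ and $e$. Together with $C$ it gives all the permutations of $e_1,\dots,e_{n-2},e$. Conjugating $s_1$ by them, we find that $G_2$ contains $1+z\otimes y_0$ for every $z\in\ker y_0$. The same then holds with $y_0$ replaced by any form in its $G_2$-orbit. Now
$$y_0\circ s_4=y_1+y_2+\psi,\qquad(y_1+y_2+\psi)\circ s_2=\psi.$$
So this orbit contains all the coordinate functions, and $G_2$ contains all the elementary matrices.
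\end{proof}

\subsection{Proof of Theorem \ref{theodichotomy} (2)}

\begin{proposition}
\label{propdense}
The group $\Lambda^1$ surjects onto $\SL(n,\Z/m\Z)$ for every $m\geq1$. In particular, every finite index subgroup of $\Lambda^1$ is Zariski-dense in $\SL(n,\R)$.
\end{proposition}

\begin{proof}
Fix a prime $p$ and $j\geq1$. Let $\mathfrak{h}_j\subset\mathfrak{sl}(n,\F_p)$ consist of the reductions of the integral matrices $Y$ with $1+p^jY\in\Lambda^1$. It is a subspace, and it is invariant under $\SL(n,\F_p)$ by Lemmas \ref{lemmaodd} and \ref{lemmatwo}.

Let $N=N_{e_0+e_1,e_2}$. Put $t=2^j$ if $p=2$, and $t=2p^j$ otherwise. The matrix $1+t(N+\frac t2N^2)$ lies in $C\cap\Lambda^1$, so $\mathfrak{h}_j$ contains a non-zero nilpotent matrix $Y$. After a change of basis, the entry $Y_{21}$ is non-zero. Apply to $Y$ the operator $\mathrm{Ad}(1+E_{12})-1$ and then $\mathrm{Ad}(1+E_{13})-1$. The result is $-Y_{31}E_{12}-Y_{21}E_{13}$. This is a nilpotent matrix of rank one, and its conjugates span $\mathfrak{sl}(n,\F_p)$. Hence $\mathfrak{h}_j=\mathfrak{sl}(n,\F_p)$.

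By induction on $j$, the group $\Lambda^1$ surjects onto $\SL(n,\Z/p^j\Z)$ for all $j$. These groups are perfect, and their only non-abelian composition factor is $\PSL(n,\F_p)$. Such factors are not isomorphic for different primes. By Goursat's lemma, $\Lambda^1$ surjects onto $\SL(n,\Z/m\Z)$ for every $m$.

Finally, the closure of a finite index subgroup of $\Lambda^1$ in $\SL(n,\Z_p)$ is open. This implies Zariski density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theodichotomy} (2)]
By Proposition \ref{propdense} and Theorem \ref{theoCSP}, $\Lambda^1$ surjects onto every finite quotient of $\SL(n,\Z)$. Moreover $\Lambda$ contains the sign change of $e_1$, which has determinant $-1$.
\end{proof}

\section{Maximality}

\subsection{A criterion for finite index}

The next proposition says that, in a thin group, the stabilizer of the tangent hyperplane at a cusp of full rank has to preserve the line of that cusp.

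\begin{proposition}
\label{propcriterion}
Let $\Delta<\SL(n,\Z)$ be Zariski-dense. Let $q$ be a rational Lorentzian form on $V$, let $v$ be a rational null vector and put $\phi=\la v,\cdot\ra$. Assume that $\Delta$ contains $\mathcal{E}_{v,u}$ for all $u$ in a rational lattice of $\ker\phi$. If some $\delta\in\Delta$ satisfies $\delta\phi=\phi$ and $\delta v\notin\Q v$, then $\Delta$ has finite index in $\SL(n,\Z)$.
\end{proposition}

\begin{proof}
Let $q'=q\circ\delta^{-1}$, with bilinear form $\la\cdot,\cdot\ra'$, and let $v'=\delta v$. Then $\la v',\cdot\ra'=\phi$. So $\Delta$ also contains the Eichler transformations $\mathcal{E}'_{v',u'}$ of $q'$ for all $u'$ in a rational lattice of $\ker\phi$. On $\ker\phi$ the forms $q$ and $q'$ are positive semi-definite, with radicals $\R v$ and $\R v'$.

The space $\{u'\in\ker\phi\mid\la u',v\ra'=0\}$ has dimension $n-2\geq2$ and does not contain $v$. It is therefore not contained in the plane spanned by $v$ and $v'$. Choose a rational vector $u'$ in this space and outside this plane. The forms $\la u',\cdot\ra$ and $\la v',\cdot\ra$ are then independent on $\ker\phi$. Choose a rational vector $u\in\ker\phi$ with
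$$\la u,v'\ra=0,\qquad\la u,u'\ra\neq0.$$
After rescaling $u$ and $u'$, the group $\Delta$ contains the exponentials of
$$N=u\otimes\phi-v\otimes\la u,\cdot\ra,\qquad N'=u'\otimes\phi-v'\otimes\la u',\cdot\ra'.$$
Both maps kill $v$ and $v'$, and both take values in $\ker\phi$. Hence
$$NN'-N'N=z\otimes\phi,\qquad\text{where }z=\la u,u'\ra'\,v'-\la u,u'\ra\,v\neq0,$$
and $z\otimes\phi$ commutes with $N$ and $N'$. So the commutator of $\exp N$ and $\exp N'$ is $1+z\otimes\phi$, and $T(\phi)\neq0$.

The space $T(\phi)$ is invariant under the stabilizer of $\phi$ in $\Delta$. The only line of $\ker\phi$ preserved by the transformations $\mathcal{E}_{v,u}$ in $\Delta$ is $\R v$. The only one preserved by the transformations $\mathcal{E}'_{v',u'}$ is $\R v'$. Thus $\dim T(\phi)\geq2$, and Proposition \ref{propVenky} applies.
\end{proof}

\subsection{Proof of Theorem \ref{theodichotomy} (3)}

We first show that a cusp can be put in general position without moving its hyperplane much.

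\begin{lemma}
\label{lemmageneric}
Let $g\in\GL(n,\Z)$ and let $\mathcal{U}$ be an open set of hyperplanes that contains $\ker g\phi_*$. There is $\gamma\in\Lambda$ such that $v=g\gamma v_*$ and $\phi=g\gamma\phi_*$ satisfy:
\begin{itemize}
\item $\ker\phi\in\mathcal{U}$;
\item $\phi\equiv y_0\pmod3$;
\item the restrictions of $\phi$ and $\la v,\cdot\ra$ to $W$ are linearly independent.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Lambda(3)$ be the kernel of the reduction of $\Lambda^1$ modulo $3$. By Proposition \ref{propdense}, the second condition holds for all $\gamma$ in some coset $\Lambda'\subset\Lambda^1$ of $\Lambda(3)$, and $\Lambda'$ is Zariski-dense in $\SL(n,\R)$. The third condition is Zariski-open in $\gamma\in\SL(n,\R)$. It is not empty, because $\SL(n,\R)$ contains an element that gives $(v,\phi)=(e_1,y_2)$. So it suffices to show that
$$\Sigma=\{\gamma\in\Lambda'\mid\ker g\gamma\phi_*\in\mathcal{U}\}$$
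is Zariski-dense.

Choose $\mathcal{E}=\mathcal{E}_{v_*,u}\in\Lambda(3)$ with $q_a(u)\neq0$. Let $\gamma\in\Lambda'$ satisfy $(\gamma\phi_*)(v_*)\neq0$. Then $\mathcal{E}^j\gamma\phi_*$ is a quadratic polynomial in $j$ whose leading coefficient is a non-zero multiple of $\phi_*$. Hence $\mathcal{E}^j\gamma\in\Sigma$ for all large $j$. A polynomial that vanishes on $\Sigma$ thus vanishes at $\mathcal{E}^j\gamma$ for every $j$, in particular at $\gamma$. These elements $\gamma$ are Zariski-dense.
\end{proof}

\begin{proposition}
\label{propnocrossing}
Let $\Delta<\GL(n,\Z)$ contain a finite index subgroup of $\Lambda$. Suppose that for some $h\in\Delta$ and $\gamma\in\Lambda$ the hyperplane $\ker h\gamma\phi_*$ meets $\Omega$. Then $\Delta$ has finite index in $\GL(n,\Z)$.
\end{proposition}

\begin{proof}
Let $\mathcal{F}$ be the set of pairs $(gv_*,g\phi_*)$ with $g\in h\Lambda$. For each such $g$, the group $\Delta$ contains the $g$-conjugate of a finite index subgroup of $\Lambda$. By Lemma \ref{lemmacusp}, it contains the Eichler transformations of $q_a\circ g^{-1}$ at $gv_*$ for a full lattice of parameters. In addition $\Delta\cap\SL(n,\Z)$ is Zariski-dense. By Proposition \ref{propcriterion}, it is enough to find $(v,\phi)\in\mathcal{F}$ and $\delta\in\Delta\cap\SL(n,\Z)$ with $\delta\phi=\phi$ and $\delta v\notin\Q v$.

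Conjugating $\Delta$ and $h$ by an element $\lambda\in\Lambda$ preserves the hypotheses and replaces $\mathcal{F}$ by $\lambda\mathcal{F}$. We distinguish two cases. In each of them we choose $(v,\phi)\in\mathcal{F}$, a value of $c$, and a rational subspace $S\subset\ker\phi$ with the following properties:
\begin{enumerate}
\item[(i)] the restriction of $q_c$ to $S$ satisfies the hypotheses of Theorem \ref{theoBHC};
\item[(ii)] $v$ is not $q_c$-orthogonal to $S$;
\item[(iii)] every element of $O_c$ that is the identity on $S^\perp$ lies in $\Lambda$.
\end{enumerate}

\emph{Case 1: some form occurring in $\mathcal{F}$ changes sign on a wall of $\Omega$.} We may assume that this wall is $\Pi$. Apply Lemma \ref{lemmageneric} to the open set of hyperplanes whose equation changes sign on $\Pi$, and let $(v,\phi)\in\mathcal{F}$ be the resulting pair. Put $c=a$ and $S=W\cap\ker\phi$.

The space $S$ meets $\Pi$, so it has signature $(n-3,1)$. If $n=4$, a primitive vector of $S\cap L$ satisfies $y_0\equiv0\pmod3$, so its norm is $y_1^2+y_2^2\not\equiv0\pmod3$. Hence $S$ has no rational null vector in that case, and (i) holds. Property (ii) is the last condition in Lemma \ref{lemmageneric}. Since $e\in S^\perp$, an element as in (iii) lies in $C$.

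\emph{Case 2: no form occurring in $\mathcal{F}$ changes sign on a wall of $\Omega$.} We may assume that the given hyperplane meets $\Omega_0$. Apply Lemma \ref{lemmageneric} to the open set of hyperplanes that meet $\Omega_0$, and let $(v,\phi)\in\mathcal{F}$ be the resulting pair. Put $S=\ker\phi$.

The form $\phi$ is not zero on $W$ and does not change sign on $\Pi$, so $S$ does not meet $\Pi$. Hence $S$ meets $\Int P_c$ for some $c$. It has signature $(n-2,1)$ for $q_c$, which gives (i). Property (ii) follows from Lemma \ref{lemmageneric} as before. If $S$ met a wall of $P_c$, then $\phi$ would vanish on that whole wall, since it does not change sign there. Then $S$ would be the span of the wall, which does not meet $\Int P_c$. So the connected set $S\cap K_c$ lies in $\Int P_c$. An element as in (iii) preserves $S\cap K_c$, and therefore lies in $A_c$.

In both cases $V=S\oplus S^\perp$. Let $\Theta$ be the group of isometries of $S$ that preserve $S\cap L$, extended by the identity on $S^\perp$. A finite index subgroup of $\Theta$ lies in $O_c$, hence in $\Lambda$ by (iii). So a finite index subgroup $\Theta'$ lies in $\Delta\cap\SL(n,\Z)$. It fixes $\phi$, because $\phi$ vanishes on $S$. By (ii), the $S$-component of $v$ is a non-zero rational vector. By (i), some $\delta\in\Theta'$ moves the line of this component. Then $\delta v\notin\Q v$.
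\end{proof}

\begin{proof}[Proof of Theorem \ref{theodichotomy} (3)]
Let $\Delta$ contain a finite index subgroup of $\Lambda$ and have infinite index in $\GL(n,\Z)$. Let $h\in\Delta$. By Proposition \ref{propnocrossing}, the connected open sets $h^{-1}\Omega$ and $h\Omega$ meet none of the hyperplanes $\ker\gamma\phi_*$. By Proposition \ref{propcone}, each of $h$ and $h^{-1}$ maps $\Omega_\Q$ into $\Omega_\Q$ or into $-\Omega_\Q$. These two sets are disjoint, so $h\Omega_\Q=\pm\Omega_\Q$. That is, $h\in M$.
\end{proof}

\subsection{Proof of Theorem \ref{theomaximal}}

We restore the index $k$ in the notation.

\begin{proof}[Proof of Theorem \ref{theomaximal}]
The group $M_k\cap\Gamma$ is commensurable with $\Lambda_k$. So it is finitely presented and has infinite index in $\Gamma$. Let $\Delta$ be a subgroup of $\Gamma$ that contains it strictly. Then $\Delta\not\subset M_k$, so $\Delta$ has finite index by Theorem \ref{theodichotomy} (3). It contains a finite index normal subgroup $\Delta_0$ of $\GL(n,\Z)$. By Theorem \ref{theodichotomy} (2), every $g\in\Gamma$ can be written as $g=\lambda\delta$ with $\lambda\in\Lambda_k$ and $\delta\in\Delta_0$. Then $\lambda\in M_k\cap\Gamma$, so $g\in\Delta$. Hence $M_k\cap\Gamma$ is maximal in $\Gamma$.

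It remains to distinguish conjugacy classes. For $(y,\xi)\in X_k$, consider the least $t$ such that $\{z\in\Omega_k\cap L\mid\xi(z)\leq t\}$ spans $V$. This number is $\Lambda_k$-invariant, so by Lemma \ref{lemmaorbits} it has a finite maximum $\tau_k$ on $X_k$. By \eqref{eqbound}, an integral point of $\Omega_k$ outside $W$ satisfies $y_0\geq2k$. The pair $(e_0,y_0)$ thus shows that $\tau_k\geq2k$.

Suppose that $g\Lambda_kg^{-1}$ is commensurable with $\Lambda_{k'}$ for some $g\in\GL(n,\Z)$. We show that $\tau_k=\tau_{k'}$. Let $(v,\phi)$ be a $\Lambda_{k'}$-translate of the pair $(v_*,\phi_*)$ attached to $k'$. Some non-trivial Eichler transformation $\mathcal{E}\in\Lambda_{k'}$ at $v$ preserves $g\Omega_k$. For $y\in V$, the vectors $j^{-2}\mathcal{E}^jy$ converge to $\kappa\,\phi(y)v$ as $j\to\infty$, with a constant $\kappa\neq0$. If $\ker\phi$ met $g\Omega_k$, the closure of $g\Omega_k$ would therefore contain both $v$ and $-v$. This contradicts Proposition \ref{propamalgam}.

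By Proposition \ref{propcone}, $g$ maps the rational points of $\Omega_k$ into $\Omega_{k'}$ or into $-\Omega_{k'}$. The same argument applies to $g^{-1}$. So $g$ or $-g$ maps $\Omega_k\cap\Q^n$ onto $\Omega_{k'}\cap\Q^n$, and $\tau_k=\tau_{k'}$. Since $\tau_k\geq2k$, each conjugacy class contains $M_k\cap\Gamma$ for only finitely many $k$.
\end{proof}

\end{document}
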